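\documentclass{amsart}

\title[$\omega$-automatic abelian groups]{The abelian groups that have an $\omega$-automatic presentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{automatic structures, B\"uchi automata, abelian groups, linear recurrences, locally compact groups}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{{\mathbf N}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
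\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\df}{\emph}
\DeclareMathOperator{\Rect}{Rect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tors}{tors}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\begin{abstract}
We classify the abelian groups whose addition can be verified by a finite automaton reading infinite words. They are exactly the finite direct sums of groups of the form $\R$, $\R/\Z[1/n]$, $\Z_p$, $(\Z/n\Z)^\N$, and countable groups generated by a linear recurrence sequence. We also show that an injective presentation determines a locally compact topology on the group, and that a compact metrizable abelian group has a Borel presentation iff its Pontryagin dual has a presentation by finite words.
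\end{abstract}

\maketitle

\section{Introduction}
An infinite decimal expansion has no last digit from which to start adding. Nevertheless, a proposed sum of two real numbers can be checked from left to right with a bounded amount of memory: one guesses the carry at each position and confirms the guess at the next one. Sums of $p$-adic integers can be checked in a similar way, and so can sums of infinite sequences of residues modulo $n$, where there is nothing to carry. The purpose of this paper is to show that, apart from a countable summand that can be described exactly, these procedures account for all abelian groups with a finite-state addition.

Let $\Sigma^\omega$ be the set of infinite words over a finite alphabet $\Sigma$. A subset of $\Sigma^\omega$, or of $(\Sigma^\omega)^n=(\Sigma^n)^\omega$, is \df{regular} if it is recognized by a B\"uchi automaton. The next definition is the special case for groups of a notion introduced by Hodgson~\cite{Hodgson} and developed by Blumensath and Gr\"adel~\cite{BG}.

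\begin{defn}
An \df{$\omega$-automatic presentation} (or just a \df{presentation}) of an abelian group $G$ is a surjection $\pi\colon D\to G$, where $D\sub\Sigma^\omega$ is regular, such that $\set{(x,y,z)\in D^3:\pi(x)+\pi(y)=\pi(z)}$ is regular. A group that has one is called \df{$\omega$-automatic}.
\end{defn}

With finite words in place of infinite ones, one obtains the \df{FA-presentable} groups \cite{KN}. By a theorem of Kaiser, Rubin, and B\'ar\'any~\cite{KRB}, these are the same as the countable $\omega$-automatic groups.

Most of the work on deciding which abelian groups can be presented by automata concerns the countable case. Khoussainov, Nies, Rubin, and Stephan~\cite{KNRS} showed that an FA-presentable abelian group has finite torsion-free rank. Tsankov~\cite{Tsankov} brought in Freiman's theorem and proved that $\Q$ and $\Q/\Z$ are not FA-presentable. Building on his method, Braun and Str\"ungmann~\cite{BS} showed that a torsion-free FA-presentable abelian group has a finitely generated subgroup whose quotient is a finite sum of Pr\"ufer groups $\Z(p^\infty)$. This condition is not sufficient, as continuum many groups satisfy it. In the other direction, Nies and Semukhin~\cite{NSem} constructed indecomposable examples of higher rank; see also \cite{NS}.

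For uncountable structures, the counting of words of bounded length, on which these restrictions rest, is no longer directly available, and the restrictions themselves fail: $\R$ is divisible and has infinite rank, and $\R/\Z$ contains $\Q/\Z$. The general theory is also much wilder. There are $\omega$-automatic structures with no injective presentation (Hjorth--Khoussainov--Montalb\'an--Nies~\cite{HKMN}), and the isomorphism problem for $\omega$-automatic structures is not analytical (Kuske--Liu--Lohrey~\cite{KLL}). The closest earlier result to ours on uncountable algebraic structures is the theorem of Abu Zaid, Gr\"adel, Kaiser, and Pakusa~\cite{AGKP} that no infinite integral domain is $\omega$-automatic.

Call an abelian group \df{recurrent} if it is generated by the terms of a sequence $\gamma_0,\gamma_1,\ldots$ that satisfies
\[ c_0\gamma_n+c_1\gamma_{n+1}+\cdots+c_k\gamma_{n+k}=0\quad\text{for all }n, \]
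where $c_0,\ldots,c_k$ are integers, not all zero. Examples are the finitely generated groups, the countable groups of finite exponent, $\Z[1/n]$, and $\Z(p^\infty)$. Proposition~\ref{p:countable} describes the structure of all recurrent groups. Our main theorem is a complete classification.

\begin{theorem}\label{th:main}
For an abelian group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is $\omega$-automatic; \label{i:aut}
\item $G$ has an injective $\omega$-automatic presentation; \label{i:inj}
\item $G$ is the direct sum of a recurrent group and finitely many groups from the list \label{i:list}
\[ \R,\qquad \R/\Z[1/n],\qquad \Z_p,\qquad (\Z/n\Z)^\N\qquad(n\ge1,\ p\text{ prime}). \]
\end{enumerate}
Moreover, $G$ is FA-presentable iff it is recurrent.
\end{theorem}

It follows, for example, that none of the following groups is $\omega$-automatic: the Baer--Specker group $\Z^\N$, the free abelian group of rank $2^{\aleph_0}$, the profinite completion of $\Z$, $\prod_p\Z/p\Z$, $\Z_p^\N$, and $(\R/\Z)^\N$. The restrictions from \cite{KNRS,Tsankov,BS} quoted above are contained in the countable case.

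The definition of a presentation involves no topology on the group, yet all the familiar examples are locally compact. Our second theorem explains this.

\begin{theorem}\label{th:top}
\begin{enumerate}
\item If $\pi$ is an injective presentation of an abelian group $G$, then there is a unique Polish group topology on $G$ for which $\pi$ is Borel, and this topology is locally compact. \label{i:lc}
\item A compact metrizable abelian group has a presentation that is a Borel map iff its Pontryagin dual is FA-presentable. \label{i:dual}
\end{enumerate}
\end{theorem}

The main step of the proof is to show, by a Ramsey argument, that every presentation is in effect positional: after the automaton is refined, the change in $\pi(x)$ caused by rewriting $x$ in a set of places, possibly infinite, does not depend on the rest of $x$. For a single cut, this is similar in spirit to the decomposition of groups definable in two orthogonal sorts studied by Berarducci and Mamino~\cite{BM}. The problem then becomes one about polynomials acting on bounded integer sequences. That formalism is familiar from symbolic covers of expansive group automorphisms \cite{Schmidt}, and roots of modulus one are a known obstruction to finite-state arithmetic in a given base \cite{FP}. For the countable summand, we follow \cite{Tsankov} in exploiting small doubling, although Freiman's elementary lemma will be enough.

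Section~\ref{s:prelim} collects the tools. In Section~\ref{s:exchange}, we prove that presentations are positional, and in Section~\ref{s:complete}, we deduce that the list in Theorem~\ref{th:main} is complete. The presentations are constructed in Section~\ref{s:constr}, and Theorem~\ref{th:top} is proved in Section~\ref{s:top}.

Throughout, groups are abelian, $0\in\N$, and $\Z_p$ and $\Q_p$ are the $p$-adic integers and numbers. The length of a word $w$ is $|w|$.

\section{Preliminaries}\label{s:prelim}
\subsection{Automata}
Our reference for automata is \cite{PP}. An \df{automaton} is a finite directed multigraph with edges labelled by letters, in which some states are \df{initial} and some edges are \df{marked}. An \df{accepting path} is an infinite path from an initial state with infinitely many marked edges. The automaton recognizes the set of labels of its accepting paths. The edge in position $n$ of a path goes from the state at time $n$ to the state at time $n+1$.

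Regular relations are Borel and are closed under first order definitions. Every non-empty regular set contains an ultimately periodic word. Given a presentation $\pi\colon D\to G$, we call a map $\phi$ from a set of infinite words to $G$ \df{regular} if $\set{(x,z):\phi(x)=\pi(z)}$ is regular.

The \df{profile} of a finite word $w$ in an automaton records, for each pair of states, whether they are joined by a path labelled $w$, and whether they are joined by such a path containing a marked edge. The profile of an infinite word is the set of states from which it labels a path with infinitely many marked edges. There are finitely many profiles, and those of finite words form a monoid. Acceptance of a word is unaffected if any number of disjoint factors are replaced by words with the same profiles.

\df{Blocking by $P$} means regarding each block of $P$ consecutive letters as one letter, in all words under consideration. It preserves regularity: the edges of the blocked automaton are the paths of length $P$, marked if they contain a marked edge. Call an automaton \df{idempotent} if every state lies on an accepting path and, for every $n\ge1$, two states are joined by a path of length $n$ (respectively, by one containing a marked edge) iff they are joined by an edge (respectively, a marked edge). An element of a finite monoid has an idempotent power. Hence every automaton becomes idempotent after blocking by any sufficiently divisible $P$ and deleting useless states.

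Let $\Gamma$ be idempotent. A strongly connected component is \df{terminal} if it contains a marked edge. In each terminal component, fix a \df{base state} $o$ and, for all states $s,s'$ of the component, a marked edge $\eps(s,s')$ from $s$ to $s'$. A \df{move} is a triple $\mu=(w,w',j)$, where $w,w'$ are paths of length $2$ with the same endpoints in a terminal component and $0\le j<4$. Put $\N_j=\set{n\ge4:n\equiv j\pmod 4}$. The move \df{applies} to an accepting path $x$ \df{along} $A\sub\N_j$ if $x$ has $w$ in positions $n,n+1$ for all $n\in A$ and has infinitely many marked edges in the other positions. We then write $x^{\mu,A}$ for the accepting path obtained by replacing these occurrences of $w$ by $w'$.

\begin{lemma}\label{l:moves}
Let $\Gamma$ be idempotent.
\begin{enumerate}
\item For each move $\mu=(w,w',j)$, there is an ultimately periodic accepting path $y_\mu$ to which $\mu$ applies along every $A\sub\N_j$.
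\item Every accepting path can be turned into one that ends with $\eps(o,o)^\omega$, for a base state $o$, by applying moves, each at most once.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $w$ goes from $s$ to $s'$, take a path of length $4+j$ from an initial state to $s$, followed by $(w\,\eps(s',o)\,\eps(o,s))^\omega$.

(ii) From some even time $n_0\ge4$ on, the path stays in one terminal component. In \df{round $j$}, for all $n\ge n_0$ in $\N_j$, we replace the edges in positions $n,n+1$ by the path $\eps(s,o)\eps(o,s')$ with the same endpoints. This uses each move with last coordinate $j$ at most once. One of the rounds $0$ and $2$ leaves infinitely many marked edges untouched. Perform it first and then the other, which leaves the new marked edges untouched. Now all edges from position $n_0$ on are marked and the state at every odd time after $n_0$ is $o$. Rounds $1$ and $3$ give the result.
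\end{proof}

\subsection{Abelian groups}
We use the following standard facts \cite{Fuchs}. A divisible subgroup is a direct summand, and a divisible group is determined by its torsion-free rank and its $p$-ranks. A \df{bounded} group (one of finite exponent) is a direct sum of cyclic groups. If the torsion subgroup $\tors A$ of $A$ is the sum of a bounded and a divisible group, then it is a direct summand. A pure subgroup that is a finite sum of groups $\Z_p$ and $\Q_p$ is a direct summand.

A group is \df{minimax} if it has a finitely generated subgroup whose quotient is a finite direct sum of Pr\"ufer groups. Call $A$ \df{small} if $nA$ is minimax for some $n\ge1$. Both properties pass to subgroups and quotients. The torsion subgroup of a small group is the direct sum of a bounded group and finitely many Pr\"ufer groups.

The recurrent groups are the quotients of the additive groups $\Z[t]/(f)$, $f\ne0$. Finite sums of them are recurrent, because one can take a common $f$ and $(\Z[t]/(f))^k\cong\Z[t]/(f(t^k))$. They are also small. Indeed, if $f=cf_0$ with $f_0$ primitive of degree $k$ and leading coefficient $a$, then $c\cdot\Z[t]/(f)\cong\Z[t]/(f_0)$ embeds in $\Z[1/a]^k$.

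From additive combinatorics we need only the following \cite[Lemma~5.13]{TV}.

\begin{lemma*}[Freiman's lemma]
If $X$ is a finite subset of a rational vector space with affine span of dimension $k$, then $|X+X|\ge(k+1)|X|-k(k+1)/2$. In particular, $|X+X|\ge(k/2+1)|X|$.
\end{lemma*}

\subsection{Bounded power series}
We identify a sequence $(x_n)$ with $\sum x_nt^n$. Let $B\sub\Z[[t]]$ and $B_\R\sub\R[[t]]$ be the $\Z[t]$-modules of bounded sequences, with the supremum norm $\nm{\cdot}$. The sets $B^d_k=\set{x\in B^d:\nm{x}\le k}$ are called \df{boxes}. Their elements are infinite words over a finite alphabet. The eventually constant sequences in $B^d$ form the submodule $(1-t)^{-1}\Z[t]^d$. For a submodule $R\le\Z[t]^d$, put $RB=\sum_{r\in R}rB\le B^d$. Call $f\in\Z[t]$ \df{hyperbolic} if $f(0)\ne0$ and $f$ has no root on the unit circle.

\begin{lemma}\label{l:series}
Let $f$ be hyperbolic, let $R\le\Z[t]^d$ be a submodule containing $f\Z[t]^d$, and put $M=\Z[t]^d/R$.
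\begin{enumerate}
\item The real vector space $B_\R/fB_\R$ is finite-dimensional.
\item $B^d/RB\cong V\times K$ as $\Z[t]$-modules, where $V$ is a finite-dimensional real vector space and $K=\prod_{p\mid f(0)}K_p$, $K_p=M\otimes_{\Z[t]}\Z_p[[t]]/(f)$, is a profinite group. The map $B^d\to V\times K$ is continuous on each box.
\item $K_p$ is the direct sum of a bounded group and finitely many copies of $\Z_p$. Moreover, $K_p\otimes\Q=(M\otimes\Q_p)/g_p(M\otimes\Q_p)$, where $g_p$ is the monic factor of $f$ over $\Q_p$ formed by the roots of $p$-adic absolute value less than $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The Laurent expansion of $1/f$ on the unit circle has summable real coefficients. Convolving it with $x\in B_\R$ gives a bounded two-sided sequence $q$ with $fq=x$. If $q^+$ is the part of $q$ in non-negative degrees, then $x-fq^+$ is a polynomial of degree less than $\deg f$. Note that on norm-bounded sets, this polynomial depends continuously on $x$ in the product topology.

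(ii) The natural map $B/fB\to B_\R/fB_\R\times\Z[[t]]/(f)$ is injective because $f$ is invertible in $\R[[t]]$. Given $y\in B_\R$ and $z\in\Z[[t]]$, let $q$ be the coefficientwise integer part of $(y-z)/f$. Then $z+fq$ has integer coefficients and lies in $y+fB_\R$, so the map is also surjective. The ring $\Z[[t]]/(f)$ is the inverse limit of the rings $\Z[t]/(f,t^n)$, of order $|f(0)|^n$, so it equals $\prod_{p\mid f(0)}\Z_p[[t]]/(f)$. Now tensor with $M$.

(iii) By the Weierstrass preparation theorem, $f$ is a unit multiple of $p^ag_p$ in $\Z_p[[t]]$ for some $a$, and $\Z_p[[t]]/(g_p)=\Z_p[t]/(g_p)$. This gives the formula for $K_p\otimes\Q$. It also shows that $p^aK_p$ is finitely generated over $\Z_p$, so $\tors K_p$ is bounded and the quotient by it is free of finite rank.
\end{proof}

\section{Exchanging pieces of words}\label{s:exchange}
Fix a presentation $\pi\colon D\to G$. Let $\cD$ be an automaton for $D$ and let $\cA$ be one for
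\[ \set{(x,x',y,y')\in D^4:\pi(x')-\pi(x)=\pi(y')-\pi(y)}. \]
A \df{template} is one of the expressions
\[ W(a,b)=ab\quad(b\text{ infinite}),\qquad W(a,b)=u(ab)^\omega\quad(b\text{ finite}), \]
where $u$ is a fixed finite word, $a$ is finite, and $a,b$ are non-empty. Write $\Rect_W(a,a';b,b')$ if $|a|=|a'|$, $|b|=|b'|$, and $\cA$ accepts
\[ \big(W(a,b),\,W(a',b),\,W(a,b'),\,W(a',b')\big). \]
This says that replacing $a$ by $a'$ has the same effect in the presence of $b$ as in the presence of $b'$. We first show that it sometimes happens and then that, up to a finite coloring, it always does.

\begin{lemma}\label{l:ramsey}
There is $L$ with the following property. Let $W$ be a template, let $a_1,\ldots,a_L$ have equal lengths, let $b_1,\ldots,b_L$ have equal lengths, and suppose that $W(a_i,b_j)\in D$ for all $i,j$. Then $\Rect_W(a_i,a_{i'};b_j,b_{j'})$ for some $i<i'$ and $j<j'$.
\end{lemma}
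\begin{proof}
Let $m$ exceed the cube of the number of $\cA$-profiles. Let $\cB$ be an automaton for the relation $\pi(x_1)+\cdots+\pi(x_m)=\pi(z)$, and let $\cB'$ be obtained by erasing $z$ from the labels. Choose $c\ge1$ such that the $c$th power of every $\cB'$-profile of a finite word is idempotent. By Ramsey's theorem, if $L$ is large, we can pass to subsequences $a_1,\ldots,a_{2m}$ and $b_1,\ldots,b_{2m}$ that are \df{homogeneous}: in each of $\cD$, $\cA$, $\cB'$, the profile of a tuple of $a$'s depends only on the order type of the tuple of indices, and likewise for the $b$'s.

Suppose first that $W(a,b)=u(ab)^\omega$. For $\iota\in\set{1,\ldots,2m}^{2c}$, put
\[ X(\iota)=u(a_{\iota_1}b_{\iota_2}\cdots a_{\iota_{2c-1}}b_{\iota_{2c}})^\omega. \]
Thus a period consists of $2c$ \df{slots}. By homogeneity, all these words are in $D$. Fix a slot $r$. We claim that the change in $\pi(X(\iota))$ caused by raising $\iota_r$ from $1$ to $2$ does not depend on the other coordinates, provided they are less than $2m$. Adding these changes over the odd $r$ then gives $\Rect_W(a_1,a_2;b_1,b_2)$.

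For $1\le k\le m$, let $x_k=X(2k-1,\ldots,2k-1)$, and let $x_k'$ be obtained from it by raising the $r$th index to $2k$. The period of the $m$-tuple $(x_1,\ldots,x_m)$ is a $c$th power, so its $\cB'$-profile is idempotent. The tuple is accepted by $\cB'$, and along an accepting path some state occurs at the end of infinitely many periods. By idempotence, there is an accepting path that reaches this state at the end of the first period and afterwards repeats a single loop, one period long. Reading the erased labels, we get $z\in D$ with $\pi(z)=\sum_k\pi(x_k)$.

If we replace one $x_k$ by $x'_k$, the tuple of indices in slot $r$ is still increasing, so the $\cB'$-profile of that slot is unchanged. Hence the path can be repaired inside the occurrences of slot $r$, in the same way in all periods after the first. We obtain $z_k\in D$, equal to $z$ outside these occurrences, with
\begin{equation}\label{eq:zk}
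\pi(z_k)-\pi(z)=\pi(x_k')-\pi(x_k).
\end{equation}
So $\cA$ accepts the quadruple $(z,z_k,x_k,x_k')$. This quadruple has the form
\[ F_k\,I_k\,F_k'\,(J_k\,F_k'')^\omega, \]
where $I_k$ and $J_k$ occupy the occurrences of slot $r$. By the choice of $m$, there are $k<l$ such that $F_k,F_k',F_k''$ have the same $\cA$-profiles as $F_l,F_l',F_l''$, respectively. Then $\cA$ accepts $F_lI_kF_l'(J_kF_l'')^\omega$. The first two coordinates of this quadruple are still $z$ and $z_k$. The last two are $x_l$ with its $r$th index changed to $2k-1$ and to $2k$.

Comparing with \eqref{eq:zk}, we see that raising $\iota_r$ from $2k-1$ to $2k$ has the same effect whether the other coordinates are all $2k-1$ or all $2l-1$. This is again a statement that $\cA$ accepts a quadruple, now of words $X(\iota)$, and we can apply homogeneity in each slot separately. We find that raising $\iota_r$ from $1$ to $2$ has the same effect for two choices of the other coordinates whenever the first choice is strictly smaller than the second in each coordinate. Taking $(2m,\ldots,2m)$ as the second choice proves the claim.

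For $W(a,b)=ab$, use the same argument with $X(\iota_1,\iota_2)=a_{\iota_1}b_{\iota_2}$ and $r=1$. Any accepting path of $\cB'$ on $(x_1,\ldots,x_m)$ will do, and the quadruples have the form $I_kF_k$ with $F_k$ infinite.
\end{proof}

Let $h$ be a homomorphism from $\Sigma^*$ to a finite monoid. For finite words, write $w\sim_hw'$ if $|w|=|w'|$ and $h(w)=h(w')$. For infinite words, write $w\sim_hw'$ if they have factorizations into non-empty finite words with the same sequence of values under $h$.

\begin{lemma}\label{l:rect}
There is such an $h$ for which $h(w)$ determines the $\cD$-profile of $w$ and, for every template,
\[ W(a,b)\in D,\quad a\sim_ha',\quad b\sim_hb'\quad\implies\quad\Rect_W(a,a';b,b'). \]
\end{lemma}
\begin{proof}
Let $\cE$ be the family of all binary relations of the form $\Rect_W(\cdot,\cdot\,;b,b')$ or $\Rect_W(a,a';\cdot,\cdot)$. They are regular. There are finitely many of them, because the parameters, including $u$, matter only through $\cA$-profiles. Let $Y$ be a non-empty set of words with a common length and a common $\cD$-profile. The restriction to $Y$ of any $E\in\cE$ is either empty or an equivalence relation. Call $Y$ \df{good} if it contains words $w_1,\ldots,w_L$, not necessarily distinct, such that any $E\in\cE$ that relates $w_i$ and $w_j$ for some $i\ne j$ relates all pairs from $Y$.

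Let $\cE(Y)$ be the set of $E\in\cE$ that have at least two classes on $Y$. If $Y$ has a sequence of $L$ terms no two of which are related by a member of $\cE(Y)$, then $Y$ is good. This includes the case $\cE(Y)=\emptyset$. Otherwise, a maximal such sequence has fewer than $L$ terms $w_i$, and $Y$ is covered by the sets $\set{w\in Y:w\mathrel{E}w_i}$, $E\in\cE(Y)$. For each of these sets $Y'$, we have $\cE(Y')\subsetneq\cE(Y)$. By induction, there is $N$ such that for every $1\le n\le\omega$, the set $\Sigma^n$ is covered by $N$ good sets, each defined by a $\cD$-profile and at most $|\cE|$ conditions $w\mathrel{E}w'$ with $E\in\cE$ and $w'\in\Sigma^n$.

A list of $N$ such definitions consists of a bounded amount of finite data and a bounded number of words of length $n$. That it defines a cover by good sets is a first order, hence regular, condition on the list. Choose the lexicographically least suitable list for each finite $n$, and an ultimately periodic one for $n=\omega$. This gives $N$ regular sets of finite words and $N$ regular sets of infinite words which cover all non-empty words, and whose parts of each given length are good. Let $h(w)$ record the profiles of $w$ in $\cD$ and in automata for these sets. Then any two $\sim_h$-related non-empty words lie in a common good set.

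Now let $a,a'$ lie in a good set $Y$ with witnesses $a_i$, and let $b,b'$ lie in a good set $Z$ with witnesses $b_j$. As $W(a,b)\in D$, all $W(a_i,b_j)$ are in $D$, and Lemma~\ref{l:ramsey} gives $\Rect_W(a_i,a_{i'};b_j,b_{j'})$ for some $i<i'$, $j<j'$. Since $Y$ is good, $\Rect_W(a,a';b_j,b_{j'})$. Since $Z$ is good, $\Rect_W(a,a';b,b')$.
\end{proof}

We can now build the refined automaton. For an accepting path $x$ of an automaton for $D$, we write $\pi(x)$ for the value of $\pi$ at the label of $x$.

\begin{prop}\label{p:exchange}
There is an automaton $\Gamma$ for $D$ with the following properties.
\begin{itemize}
\item[(E1)] If $uv$ and $u'v'$ are accepting paths, where $u$ and $u'$ have the same length and end in the same state, then $\pi(uv)+\pi(u'v')=\pi(uv')+\pi(u'v)$.
\item[(E2)] Let $x,y$ be accepting paths and $J\sub\N$. Suppose that both paths have infinitely many marked edges in positions outside $J$, and that they are in the same state at every time $n$ such that exactly one of $n-1$, $n$ is in $J$. If $x',y'$ are obtained by exchanging the edges of $x$ and $y$ in the positions in $J$, then $\pi(x')+\pi(y')=\pi(x)+\pi(y)$.
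\end{itemize}
\end{prop}
\begin{proof}
Take $h$ from Lemma~\ref{l:rect}. By Ramsey's theorem, each $x\in D$ admits \df{cuts} $0<n_0<n_1<\cdots$ such that all $h(x[n_i,n_{i+1}))$ are equal to one idempotent $e$. Given $x$ and such cuts, define the state at time $n$ to consist of:
\begin{itemize}
\item $e$, and a bit saying whether $n$ is a cut;
\item $\gamma=h(x[0,n))$;
\item $\alpha=h(x[n_i,n))$ for the last cut $n_i\le n$, or a special symbol if there is none;
\item $\beta=h(x[n,n_j))$ for the first cut $n_j>n$.
\end{itemize}
The states, initial states, and labelled edges of $\Gamma$ are all those that arise in this way. An edge is marked if it ends at a cut.

Along any accepting path of $\Gamma$, declare the cuts to be the times indicated by the bit. Then $e$ is constant and $\gamma,\alpha,\beta$ have their stated meanings for the label of the path. This follows by forward induction for $\gamma$ and $\alpha$, and by backward induction from the next cut for $\beta$. At a cut, $\beta=e$. So the label has a factorization with values $\gamma,e,e,\ldots$, as does some word of $D$. Hence $\Gamma$ recognizes $D$.

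In (E1), the labels of $u,u'$ have the same value $\gamma$, and those of $v,v'$ both factor with values $\beta,e,e,\ldots$. So (E1) follows from Lemma~\ref{l:rect} for the first template. It implies (E2) for finite $J$, by exchanging tails at each endpoint in turn.

Next consider a \df{long} exchange. By this we mean that $x=u(ab)^\omega$ and $y=u'(a'b')^\omega$, where corresponding paths have the same length and end in the same state, each of $a,a',b,b'$ has at least two marked edges, and $a$ is exchanged with $a'$ throughout. The value under $h$ of the label of a path with at least two marked edges is $\beta e\alpha$, where $\beta$ is read at its start and $\alpha$ at its end. So Lemma~\ref{l:rect} gives
\[ \pi(u(a'b)^\omega)-\pi(u(ab)^\omega)=\pi(u(a'b')^\omega)-\pi(u(ab')^\omega). \]
By (E1), we can replace $u$ by $u'$ on the right. Thus a long exchange preserves $\pi(x)+\pi(y)$.

Finally, the counterexamples $(x,y,J)$ to (E2) form a regular set, so it suffices to treat ultimately periodic triples. Choose $n_0\notin J$ and $P$ such that the triple has period $P$ from $n_0$ on. First exchange the finite set $J\cap[0,n_0)$. The rest of $J$ is a disjoint union of finitely many sets $[s,s')+8P\N$, where $[s,s')\sub[n_0,n_0+8P)$ is a maximal interval of $J$, necessarily of length less than $P$. We exchange these sets one at a time. Between these steps, both paths have period $8P$ from $n_0$ on, and each has a marked edge, outside $J$, in any $P$ consecutive positions from $n_0$ on. The exchange on $[s,s')+8P\N$ is the exchange on $[s,s'+3P)+8P\N$ followed by the exchange on $[s',s'+3P)+8P\N$. Both of these are long.
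\end{proof}

\section{Proof that the list is complete}\label{s:complete}
Replace $D$ by the set of accepting paths of the automaton $\Gamma$ from Proposition~\ref{p:exchange}. This gives a new presentation, with the same regular maps into $G$. Let $\cC$ be an automaton for its addition. Properties (E1) and (E2) survive blocking, so we may assume that $\Gamma$ and $\cC$ are both idempotent. Let $D_0$ be the set of accepting paths of $\Gamma$ that end with $\eps(o,o)^\omega$ for a base state $o$. It is countable and regular.

\begin{lemma}\label{l:linear}
There are $d\ge1$ and a homomorphism $\psi\colon B^d\to G$, regular on each box, such that $G=\psi(B^d_1)+\pi(D_0)$.
\end{lemma}
\begin{proof}
For a move $\mu=(w,w',j)$ and $A\sub\N_j$, put $\lambda_\mu(A)=\pi(y_\mu^{\mu,A})-\pi(y_\mu)$. This is a regular function of $A$. If $\mu$ applies to $x$ along $A$, then (E2) for the paths $x$ and $y_\mu^{\mu,A}$ gives
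\begin{equation}\label{eq:move}
\pi(x^{\mu,A})-\pi(x)=\lambda_\mu(A).
\end{equation}
Taking $x=y_\mu^{\mu,A'}$ with $A'$ disjoint from $A$, we see that $\lambda_\mu$ is finitely additive. Therefore
\[ q\mapsto\sum_{k\in\Z}k\,\lambda_\mu(\set{n\in\N_j:q_n=k}) \]
is a homomorphism $B\to G$, regular on each box. Let $d$ be the number of moves and let $\psi\colon B^d\to G$ be the sum of these homomorphisms. The required equality follows from \eqref{eq:move} and Lemma~\ref{l:moves}(ii).
\end{proof}

\begin{lemma}\label{l:recurrent}
The subgroup generated by $\pi(D_0)$ is recurrent.
\end{lemma}
\begin{proof}
For each state $q$ of $\Gamma$, choose an edge $e_q$ from $q$ to a base state $o$, taking $e_o=\eps(o,o)$ for base states, and put $v_q=e_q\,\eps(o,o)^\omega$. For a non-empty path $u$ from an initial state to $q$, put $[u]=\pi(uv_q)$. These elements make up $\pi(D_0)$, and $[ue_q]=[u]$.

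In an idempotent automaton, call a state \df{live} if it can be reached from an initial state at some positive time, or equivalently at all positive times. Call an edge live if its source is. For a live edge $e$ of $\Gamma$ and $n\ge1$, put
\[ \phi_n(e)=[ue]-[u], \]
where $u$ is any path of length $n$ from an initial state to the source of $e$. By (E1), this does not depend on $u$. Our subgroup is generated by the $\phi_n(e)$ and the finitely many $[u]$ with $|u|=1$. So it suffices to show that each sequence $\phi(e)=(\phi_n(e))_{n\ge1}$ satisfies a non-trivial recurrence.

For a live state $s$ of $\cC$ and $n\ge1$, put $c_n(s)=[u]+[u']-[u'']$, where $(u,u',u'')$ labels a path of length $n$ from an initial state to $s$. This, too, is well defined. To see it, fix a triple $(v,v',v'')$ accepted from $s$. Then $\pi(uv)+\pi(u'v')=\pi(u''v'')$, and by (E1), the difference $\pi(uv)-[u]$ and the two analogous ones do not depend on the choice of $(u,u',u'')$.

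Let $t$ act on sequences in $G$ by $(t\gamma)_n=\gamma_{n+1}$. For each live edge $s\to s'$ of $\cC$ with label $(e,e',e'')$, we have
\begin{equation}\label{eq:carry}
t\,c(s')-c(s)=\phi(e)+\phi(e')-\phi(e'').
\end{equation}
Tensor the $\Z[t]$-module of sequences with $\Q(t)$ and denote images by a bar. We must show that $\bar\phi(e)=0$. Consider the finite sets
\[ X_n=\Big\{\sum_{i=1}^nt^i\bar\phi(u_i):u_0u_1\cdots u_n\text{ is a path of }\Gamma\text{ from an initial state}\Big\}. \]
Since $\phi(e_q)=0$ for live $q$, we have $X_n\sub X_{n+1}$. Given two paths as in the definition of $X_n$, extend them to accepting paths, choose a path representing their sum, and let $s_0,s_1,\ldots$ be the states of an accepting path of $\cC$ on the triple. Multiplying \eqref{eq:carry} for the edge in position $i$ by $t^i$ and summing, we see that the sum of the two corresponding elements of $X_n$ lies in $X_n+t^{n+1}\bar c(s_{n+1})-t\,\bar c(s_1)$. Hence $|X_n+X_n|\le k^2|X_n|$, where $k$ is the number of states of $\cC$.

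By Freiman's lemma, $\bigcup_nX_n$ spans a finite-dimensional space over $\Q$. This space contains $t^n\bar\phi(e)\in X_n-X_{n-1}$ for all $n\ge2$, which forces $\bar\phi(e)=0$.
\end{proof}

It remains to understand the kernel of $\psi$. Blocking by $P$ identifies $B^d$ with $B^{dP}$ and the old $t^P$ with the new $t$. It preserves the boxes and the conclusions of the last two lemmas, and we keep the same notation after it.

\begin{lemma}\label{l:relations}
Let $\psi\colon B^d\to G$ be a homomorphism that is regular on each box, let $Z\sub D$ be countable and regular, and let $k\ge1$. After blocking, there is a submodule $R\le\Z[t]^d$ such that $\psi(RB)=0$ and
\[ \set{x\in B^d_k:\psi(x)\in\pi(Z)}\sub RB+(1-t)^{-1}\Z[t]^d. \]
\end{lemma}
\begin{proof}
Block so that $\set{(x,z)\in B_k^d\times Z:\psi(x)=\pi(z)}$ is recognized by an idempotent automaton. Let $\mu=(w,w',j)$ be a move of this automaton. The $z$-labels of $w$ and $w'$ are equal, for otherwise the paths $y_\mu^{\mu,A}$ would give uncountably many elements of $Z$. Hence $\psi$ takes the same value at the $x$-labels of $y_\mu^{\mu,A}$ and $y_\mu$.

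The difference of these labels is $r\sum_{n\in A}t^{n-4}$, where $r=r_{w,w'}\in\Z[t]^d$ is $t^4$ times the difference of the $x$-labels of $w'$ and $w$. As $j$ and $A$ vary, the series $\sum_{n\in A}t^{n-4}$ generate $B$, so $\psi(rB)=0$. Let $R$ be generated by all the $r_{w,w'}$. Applying a move changes the $x$-label of a path by an element of $RB$, so the inclusion follows from Lemma~\ref{l:moves}(ii).
\end{proof}

The next proposition contains everything that we will use about $\omega$-automatic groups.

\begin{prop}\label{p:structure}
Let $\pi\colon D\to G$ be a presentation. There are a recurrent subgroup $H\le G$, a homomorphism $\psi\colon B^d\to G$, a hyperbolic polynomial $f$, and a submodule $R\le\Z[t]^d$ containing $f\Z[t]^d$, such that $\set{(x,z):\psi(x)=\pi(z)}$ is Borel,
\[ G=\psi(B^d)+H,\qquad\text{and}\qquad RB\sub\ker\psi\sub RB+(1-t)^{-1}\Z[t]^d. \]
\end{prop}
\begin{proof}
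Start with $\psi$ from Lemma~\ref{l:linear} and the subgroup $H$ from Lemma~\ref{l:recurrent}. Let $R_0$ be given by Lemma~\ref{l:relations} for $Z=D_0$ and $k=3$. For every $x\in B^d_1$, there is $y\in B^d_1$ with $\psi(2x-y)\in\pi(D_0)$, and therefore
\begin{equation}\label{eq:double}
2x-y\in R_0B+(1-t)^{-1}\Z[t]^d.
\end{equation}

We claim that for every $\zeta\in\C$ with $|\zeta|=1$, the vectors $r(\zeta)$, $r\in R_0$, span $\C^d$. Otherwise some linear form $\chi\ne0$ vanishes on them. For $x\in B^d$, put
\[ \nu(x)=\limsup_{\ell\to\infty}\ \frac1\ell\sup_{m,m'\ge\ell}\Big|\sum_{n<\ell}\zeta^n\chi(x_{m+n}-x_{m'+n})\Big|. \]
This is a seminorm, and it vanishes on eventually constant sequences. It vanishes on $R_0B$ as well: if $x\in R_0B$, then $\chi(x)=(t-\zeta)q$ for a bounded complex sequence $q$, and $\sum_{n<\ell}\zeta^n\chi(x_{m+n})=q_{m-1}-\zeta^\ell q_{m+\ell-1}$ is bounded. The supremum $\sigma$ of $\nu$ on $B^d_1$ is finite. It is positive, because $B^d_1$ contains a sequence in which every finite word over its alphabet occurs infinitely often, and $|\sum_{n<\ell}\pm\zeta^n|\ge\ell/2$ for suitable signs. But \eqref{eq:double} gives $2\sigma\le\sigma$. This proves the claim.

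Consider a matrix whose columns generate $R_0$. Its $d\times d$ minors $\delta$ annihilate $\Z[t]^d/R_0$ and, by the claim, have no common zero on the unit circle. So for large $N$, the polynomial $t^N\sum_\delta\delta(t)\delta(t^{-1})$ annihilates this module and has no zero on the circle. Write it as $t^af$ with $f$ hyperbolic. Replace $\psi$ by $x\mapsto\psi(t^ax)$, and enlarge $H$ by finitely many generators so that still $G=\psi(B^d)+H$. Now $\psi(fB^d)=0$.

Next we show that $\ker\psi$ is generated by $fB^d$ and its intersection with one box. By Lemma~\ref{l:series}(i), there are $x^1,\ldots,x^s\in\ker\psi$ such that every $x\in\ker\psi$ can be written as $\sum_i\alpha_ix^i+fq$ with $\alpha_i\in\R$ and $q\in B_\R^d$. Then $x-\sum_i\lfloor\alpha_i\rfloor x^i-f\lfloor q\rfloor$ lies in $\ker\psi\cap B^d_k$, where $k$ is the sum of the $\nm{x^i}$ and of the absolute values of the coefficients of $f$. The $x^i$ lie in this box too.

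Apply Lemma~\ref{l:relations} with this $k$ and $Z=\set{z_0}$, where $z_0$ is ultimately periodic and $\pi(z_0)=0$. It involves blocking by some $P$. Add to the resulting submodule the old $f\Z[t]^d$, and call the sum $R$. The inclusions for $\ker\psi$ now hold. Finally, replace $f$ by the hyperbolic polynomial $f^*$ defined by $f^*(t^P)=\prod_{\xi^P=1}f(\xi t)$. As $f(t)$ divides $f^*(t^P)$ in $\Z[t]$, we have $f^*\Z[t]^d\sub R$ in the new variable. The relation $\psi(x)=\pi(z)$ is Borel because, up to blocking, it is regular on each box.
\end{proof}

By Lemma~\ref{l:series}, $\psi$ induces a homomorphism
\begin{equation}\label{eq:Phi}
\Phi\colon V\times K\to G,\qquad\text{with}\quad G=\Phi(V\times K)+H.
\end{equation}
Its kernel $Y$ is contained in the image of $(1-t)^{-1}\Z[t]^d$, which is a quotient of $(\Z[t]/(f))^d$. Thus $Y$ is countable and small.

\begin{proof}[Proof of \eqref{i:aut}$\Rightarrow$\eqref{i:list} in Theorem~\ref{th:main}]
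Write $K$ as the direct sum of a bounded group and $K_0=\prod_{p\in S}\Z_p^{k_p}$, with $S$ finite. Let $Y_1=Y\cap(V\times K_0)$. It is a torsion-free minimax group, of rank $r$, say. Let $K_1$ be the closure of its projection to $K_0$, and put $A=V\times K_1$.

For every prime $p$, the subgroup $pK_1$ is open in $K_1$, so $A=pA+Y_1$. Hence $\Phi(A)\cong A/Y_1$ is divisible and splits off from $G$. If $A\ne0$, it has torsion-free rank $2^{\aleph_0}$. Its $p$-rank is at most $r$ for all $p$. It equals $r$ for almost all $p$, because $Y_1$ is minimax and $A$ is $p$-divisible for $p\notin S$. So $\Phi(A)$ is zero or is the direct sum of $\R$, $(\R/\Z[1/n])^r$, and finitely many Pr\"ufer groups, for some $n$.

It remains to treat $G'=G/\Phi(A)$. The group $K_0/K_1$ embeds in $G'$ and is the direct sum of a finite group and a group $U_0=\prod_{p\in S}\Z_p^{l_p}$. The quotient $G'/U_0$ is the sum of a bounded subgroup and the image of $H$, so it is small. As $T=\tors G'$ embeds in it, $T$ is the direct sum of a bounded group $T_0$ and finitely many Pr\"ufer groups. Hence $G'\cong T\oplus G'/T$.

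Let $U$ be the pure closure of $U_0$ in $G'/T$. Then $U_0\sub U\sub\prod_{p\in S}\Q_p^{l_p}$. Thus $U$ is open, hence closed, in this product, and so it is a module over $\prod_{p\in S}\Z_p$. It is therefore a finite sum of groups $\Z_p$ and $\Q_p$, and it is a direct summand of $G'/T$. Its complement is a quotient of $H$, so is recurrent. Also, $\Q_p\cong\R$ as a group.

Only $T_0$ is left. Its complement in $G$ is the sum of a divisible and a torsion-free group. Hence the number of summands $\Z/p^{j+1}\Z$ in $T_0$ is the dimension of $(p^jG)[p]/(p^{j+1}G)[p]$, where $[p]$ denotes the $p$-torsion. This space is the quotient of a regular set by a regular equivalence relation. A Borel equivalence relation has countably many or $2^{\aleph_0}$ classes by Silver's theorem \cite{Kechris}. So $T_0$ is the direct sum of a countable bounded group and finitely many groups $(\Z/p^{j+1}\Z)^\N$. All the countable summands that we have found are recurrent, and so is their sum.
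\end{proof}

\section{Construction of the presentations}\label{s:constr}
\subsection{The countable case}
For a small group $A$, let $V_p(A)$ be the largest divisible subgroup of $(A/\tors A)\otimes\Z_p$. It is a subspace of the finite-dimensional space $A\otimes\Q_p$, and it is zero for almost all $p$. Call a subspace of $A\otimes\Q_p$ \df{algebraic} if it is spanned by vectors whose coordinates in a basis of $A\otimes\Q$ are algebraic over $\Q$.

\begin{prop}\label{p:countable}
For a countable abelian group $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is FA-presentable;
\item $A$ is recurrent;
\item $A$ is small and $V_p(A)$ is algebraic for every prime $p$.
\end{enumerate}
\end{prop}
\begin{proof}
(i)$\Rightarrow$(ii). Padding finite words makes $A$ an $\omega$-automatic group. Now use Section~\ref{s:complete}, noting that the non-zero groups in the list of Theorem~\ref{th:main} are uncountable.

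(ii)$\Rightarrow$(iii). We know that $A$ is small, and $A/\tors A$ is a quotient of $\Z[t]/(f)$ for a primitive $f$. Over $\Z_p$, $f$ is a unit multiple of $gg'$, where $g=\prod_{|\lambda|_p\le1}(t-\lambda)$ and $g'=\prod_{|\lambda|_p>1}(1-t/\lambda)$, with $\lambda$ running over the roots of $f$. Since $g'\equiv1\pmod p$,
\[ \Z_p[t]/(f)=\Z_p[t]/(g)\times\Z_p[t]/(g'). \]
The first factor is finitely generated over $\Z_p$, and $p$ is invertible in the second. So $V_p(A)$ is the image of the second factor. That factor is spanned by the $t^ig$, which have algebraic coefficients.

(iii)$\Rightarrow$(i). Countable bounded groups and Pr\"ufer groups are FA-presentable, and so are finite sums of FA-presentable groups. We may therefore assume that $A$ is torsion-free. Choose coordinates so that $\Z^r\le A\le\Q^r$ and $A/\Z^r$ is divisible. The $p$-part of $A/\Z^r$ is $(V_p(A)+\Z_p^r)/\Z_p^r$. Vectors with algebraic coordinates are dense in $V_p(A)$, so $V_p(A)\cap\Z_p^r$ has a $\Z_p$-basis consisting of such vectors. List these bases, for all $p$, as $v_i\in\Z_{p_i}^r$, $1\le i\le s$. Identifying $\Q/\Z$ with $\bigoplus_p\Q_p/\Z_p$, we have an isomorphism
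\begin{equation}\label{eq:prufer}
\bigoplus_i\Q_{p_i}/\Z_{p_i}\to A/\Z^r,\qquad(x_i)\mapsto\sum_ix_iv_i.
\end{equation}
We give each summand its own numeration system and send all the carries to $\Z^r$, in the manner of the amalgamations of \cite{NSem}.

Fix $i$ and drop it from the notation. Let $F\sub\Q_p$ be the number field generated by the coordinates of $v$, let $\cO$ be its ring of integers, and let $\fp$ be the prime given by the inclusion, so that $F_\fp=\Q_p$. The ideal $I=\set{x\in\cO:xv\in\cO^r}$ is prime to $\fp$. The covolume of $\fp^{-k}$ in $F\otimes\R$ tends to $0$. So by Minkowski's theorem, some $\fp^{-k}$ contains an element $\theta\ne0$ all of whose archimedean absolute values are less than $1$. It is integral at the primes other than $\fp$, and $|\theta|_p>1$ by the product formula. Choose a set of digits $\Delta\sub I$, containing $0$, that represents $\Z_p/\theta^{-1}\Z_p$. Each $x\in\Q_p/\Z_p$ has a unique representative that is a finite sum
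\[ \sigma(x)=\sum_{n\ge1}d_n\theta^n\in F,\qquad d_n\in\Delta. \]

Suppose that $x+x'=x''$, and put $c_n=d_n+d_n'-d_n''$. The carries $k_m=\sum_{n>m}c_n\theta^{n-m}$ are eventually zero and satisfy
\[ k_{m-1}=\theta(c_m+k_m),\qquad k_0=\sigma(x)+\sigma(x')-\sigma(x'')\in\Z_p. \]
By their definition, they lie in $I$ locally at every prime other than $\fp$, and their archimedean absolute values are uniformly bounded. By the recursion, they lie in $\Z_p$. So they belong to a fixed finite subset of $I$. Conversely, if an eventually zero sequence in this finite set satisfies the recursion, then $x+x'=x''$. Thus an automaton can verify the addition and determine $k_0$.

Put $\rho(x)=\Tr_{F/\Q}(\sigma(x)v)\in\Q^r$. The vector $\sigma(x)v$ is integral away from $\fp$, and the trace is the sum of the local traces. So $\rho(x)\equiv xv\pmod{\Z^r}$. By \eqref{eq:prufer}, each element of $A$ is uniquely of the form $m+\sum_i\rho_i(x_i)$ with $m\in\Z^r$. Write $m$ in binary and the digits of each $x_i$ on a separate track. To add two elements, add the corresponding $x_i$, add the integer parts, and correct the latter sum by $\sum_i\Tr(k_{0,i}v_i)\in\Z^r$. The correction takes finitely many values, so this is an automatic presentation.
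\end{proof}

\begin{remark}
For $\alpha\in\Z_p$, let $A_\alpha\le\Q^2$ be generated by $\Z^2$ and the vectors $p^{-n}(1,\alpha\bmod p^n)$. All these groups satisfy the necessary condition of \cite{BS}. The space $V_p(A_\alpha)$ is spanned by $(1,\alpha)$, so $A_\alpha$ is FA-presentable iff $\alpha$ is an algebraic number.
\end{remark}

\subsection{The compact case}
The same numeration systems, read in the other direction, present the dual groups.

\begin{prop}\label{p:compact}
If $A$ is recurrent, then its Pontryagin dual $\hat A$ has an injective Borel presentation.
\end{prop}
\begin{proof}
The dual of $\tors A$ is a finite product of finite groups and groups $(\Z/n\Z)^\N$ and $\Z_p$, whose usual presentations are injective and continuous. So assume that $A$ is torsion-free and keep the notation of the previous proof. An element $(y,(z_i))$ of $\R^r\times\prod_i\Z_{p_i}$ defines the character $a\mapsto y\cdot a-\sum_iz_ix_i\in\R/\Z$, where $(x_i)$ corresponds to $a+\Z^r$ under \eqref{eq:prufer}. Dualizing $0\to\Z^r\to A\to A/\Z^r\to0$ shows that this induces an isomorphism
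\[ \hat A\cong\Big(\R^r\times\prod_i\Z_{p_i}\Big)\Big/\set{(m,(m\cdot v_i)_i):m\in\Z^r}. \]
Use the fundamental domain $[0,1)^r\times\prod_i\Z_{p_i}$. Write the real coordinates in binary, avoiding tails of $1$'s, and write each $z_i$ in the unique form $\sum_{n\ge0}d_n\theta_i^{-n}$ with $d_n\in\Delta_i$.

Adding the real coordinates produces an overflow $m\in\set{0,1}^r$. It remains to verify, for each $i$, a relation $z+z'-w=z''$, where $w=m\cdot v_i\in F\cap\Z_p$ is one of finitely many constants. With $c_n$ as before, put $k_0=-w$ and $k_{n+1}=\theta(k_n+c_n)$. The relation holds iff all $k_n$ are in $\Z_p$. In that case, they lie in the fractional ideal $\cO+\cO w$ and have uniformly bounded archimedean absolute values. So they range over a fixed finite set, and an automaton can keep track of them.
\end{proof}

We can now finish the proof of Theorem~\ref{th:main}. Its last sentence is part of Proposition~\ref{p:countable}, and \eqref{i:inj}$\Rightarrow$\eqref{i:aut} is trivial. For \eqref{i:list}$\Rightarrow$\eqref{i:inj}, it suffices to present each summand injectively. Recurrent groups are covered by Proposition~\ref{p:countable}, and $\R$ is presented in binary with the integer and fractional parts on two tracks. Proposition~\ref{p:compact} covers $\Z_p$, $(\Z/n\Z)^\N$, and the dual of $\Z[1/n]$. This last group is divisible, has cardinality $2^{\aleph_0}$, and has $p$-rank $0$ if $p\mid n$ and $1$ otherwise. Hence it is isomorphic to $\R/\Z[1/n]$. \qed

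\section{Topological groups}\label{s:top}
We prove Theorem~\ref{th:top} using the homomorphism $\Phi$ from \eqref{eq:Phi}. By Proposition~\ref{p:structure} and Lemma~\ref{l:series}(ii), the set
\[ \set{(e,z)\in(V\times K)\times D:\Phi(e)=\pi(z)} \]
is analytic. Recall from \cite{Kechris} that a map between standard Borel spaces with analytic graph is Borel, that a Borel bijection between such spaces has a Borel inverse, and that a Borel homomorphism between Polish groups is continuous.

\subsection{Injective presentations}
Suppose that $\pi$ is injective. Give $H$ the discrete topology. Then $\Omega=V\times K\times H$ is a locally compact Polish group, and \eqref{eq:Phi} gives a surjective homomorphism $\Psi\colon\Omega\to G$. Let $N$ be its kernel. The map $\pi^{-1}\Psi$ has analytic graph, so it is Borel.

On the closure $\overline N$, this map is invariant under the dense subgroup $N$. By the topological zero--one law, it is constant on a comeager subset of $\overline N$. Hence one coset of $N$, and therefore every coset, is comeager in $\overline N$, and so $N=\overline N$. The isomorphism $G\cong\Omega/N$ now gives $G$ a locally compact Polish topology. In it, $\pi$ has analytic graph and is Borel. Any two Polish group topologies making $\pi$ Borel have the same Borel sets, so they coincide. This proves Theorem~\ref{th:top}\eqref{i:lc}.

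\subsection{Compact groups}
One direction of Theorem~\ref{th:top}\eqref{i:dual} follows from Propositions~\ref{p:countable} and \ref{p:compact}. For the other, let $G$ be compact and metrizable and let $\pi$ be Borel. We verify condition (iii) of Proposition~\ref{p:countable} for $\hat G$. Note that this condition is preserved in both directions by homomorphisms with finite kernel and cokernel.

The homomorphism $\Phi$ has analytic graph, so it is continuous. Its image is $\sigma$-compact and has countable index, so by Baire's theorem it is open, and hence has finite index. Its kernel $Y$ is closed and countable, hence discrete, and it is cocompact by the open mapping theorem. Therefore $Y=(Y\cap K)\oplus\Lambda$, where $Y\cap K$ is finite and $\Lambda$ projects isomorphically onto a full lattice in $V$. It is thus enough to consider the dual of $(V\times K)/\Lambda$, which is isomorphic to
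\[ A=\set{(\xi,\kappa)\in\Hom(\Lambda,\R)\times\hat K:\xi\equiv\kappa|_\Lambda\pmod\Z}. \]
Here $\Lambda$ is mapped to $K$ by the projection.

The quotient of $A$ by $\Hom(\Lambda,\Z)$ is $\hat K$. By Lemma~\ref{l:series}(iii), this is the sum of a bounded group and finitely many Pr\"ufer groups. So $A$ is small, and the first coordinate embeds $A/\tors A$ in $\Hom(\Lambda,\Q)$. The $p$-part of the divisible subgroup of $\hat K$ consists of the reductions of the $\Z_p$-linear maps $K_p\to\Q_p$. It follows that $V_p(A)$ is the image of the restriction map
\[ \Hom_{\Q_p}(K_p\otimes\Q,\Q_p)\to\Hom(\Lambda,\Q_p). \]

By Lemma~\ref{l:series}(iii), the domain is the space of linear forms on $M\otimes\Q_p$ that vanish on $g_p(M\otimes\Q_p)$. As $M\otimes\Q$ is finite-dimensional and $g_p$ has algebraic coefficients, this space is spanned by forms that take algebraic values on $M\otimes\Q$. By Proposition~\ref{p:structure}, for each $y\in\Lambda$, the element $(1-t)y$ is the image of an element of $M$. Since $f(1)\ne0$, multiplication by $1-t$ is invertible on $M\otimes\Q$ and on $K_p\otimes\Q$. So the image of $\Lambda$ in $K_p\otimes\Q$ is contained in that of $M\otimes\Q$, and our spanning forms take algebraic values on $\Lambda$. Hence $V_p(A)$ is algebraic, and $\hat G$ is FA-presentable. \qed

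\end{document}
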